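\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem*{itheorem}{Main theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Jord}{Jord}
\DeclareMathOperator{\SJord}{SJord}
\DeclareMathOperator{\Inner}{Inner}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Proj}{Proj}
\def\k{\Bbbk}
\def\cE{\mathcal{E}}
\def\cN{\mathcal{N}}
\def\cO{\mathcal{O}}
\def\cZ{\mathcal{Z}}
\newcommand{\gen}[1]{\langle #1\rangle}

\begin{document}

\title[Glennie's identity generates all special identities]{Glennie's identity generates all special identities of Jordan algebras}
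\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The symmetrized product of an associative algebra satisfies identities that do not follow from the Jordan identity. The first explicit one, of degree eight, was found by Glennie in the 1960s. We prove that over a field of characteristic zero it implies all the others, in any number of variables. In particular, the variety generated by special Jordan algebras is finitely based. Following Dotsenko and Kashuba, we study the Tits--Kantor--Koecher algebra of the free special Jordan algebra inside matrices over the free associative algebra, where relations are easy to list. We then descend to Jordan elements along a filtration that comes from Poisson superalgebras.
\end{abstract}

\maketitle

\section{Introduction}

All identities of the commutator of associative algebras follow from anticommutativity and the Jacobi identity. Jordan algebras were meant to axiomatize the product $x\circ y=\frac12(xy+yx)$ in the same way, but Albert and Paige \cite{AP} showed that they do not. There are nonzero elements of the free Jordan algebra that vanish in every associative algebra; they are called \emph{special identities}, or \emph{s-identities}. This paper determines all of them in characteristic zero.

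The first explicit s-identity, denoted $G_8$, is due to Glennie \cite{Gl}. Shestakov found a short equivalent form of it, see \cite{Sv1,Sv2}. The associative polynomial $[[x,y]^3,z]$ is the expansion of a Jordan polynomial $\Sh_{x,y}(z)$, and the identity says that $\Sh_{x,y}$ is a derivation:
\begin{equation}\label{eq:Sh}
\Sh_{x,y}(z^2)=2\,z\circ\Sh_{x,y}(z).
\end{equation}
It has remained open whether $G_8$ implies all s-identities (see, for instance, the introduction of \cite{Dz}), and, as far as we know, whether any finite set of them does. The closest result is that of Sverchkov \cite{Sv2}, who proved that $G_8$ implies all s-identities in three variables. In three variables, the Jordan elements of the free associative algebra are just the elements fixed by reversal of words, and this fails from four variables on \cite{Co}. For more variables, the free Jordan algebra and the free special Jordan algebra have been computed in low degrees \cite{DH,MS}.

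\begin{itheorem}
Over a field of characteristic zero, every s-identity is a consequence of Glennie's identity $G_8$. In other words, the special Jordan operad is presented by commutativity, the Jordan identity, and $G_8$.
\end{itheorem}

Our starting point is an idea of Dotsenko and Kashuba \cite{DK}. Let $J$ be the free special Jordan algebra inside the free associative algebra $T$. They realize the Tits--Kantor--Koecher algebra $\mathfrak{sl}_2\otimes J\oplus[J,J]$ inside a free associative algebra of the Tits--Kantor--Koecher category, which in degrees at least two consists of $2\times2$ matrices over $T$. They also show that this ambient algebra, unlike the Lie algebra, has easily computable homology. We likewise write down the relations of $J$ in the ambient algebra, where they form a very simple exact complex. The difficulty is to return to $J$, since the relations so obtained involve non-Jordan elements.

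For this we filter $T$, using the quantization by which Shestakov \cite{Sh} proved that Kantor doubles of Poisson superalgebras satisfy all s-identities. In Section \ref{sec:Poisson}, we study the algebra of leading terms of this filtration. In Section \ref{sec:ass}, we deduce that a skew element $g\in T$ for which $[g,z]$ is a Jordan element is a combination of elements $[f,h]$ and $[f,h]^3$ with $f,h\in J$; for two generators, this is due to Sverchkov \cite{Sv1}. In Section \ref{sec:Jord}, we show that all s-identities vanish once these elements act by derivations.

\section{Conventions and recollections}

The ground field $\k$ has characteristic zero. In each degree, every construction below is a polynomial functor of the space $V$ of generators. Such functors are completely reducible and can be evaluated on superspaces. A statement about natural maps between them may be checked on multilinear elements, or for $V$ of large dimension and purely even, or for $V$ of large dimension and purely odd. Formulas written for arguments of one parity extend to the others by linearization and the sign rule. We let $B=\Pi V$ be $V$ with the opposite parity, so that $S^kB$ and $\Lambda^kB$ are identified with $\Lambda^kV$ and $S^kV$. Schur functors are denoted $S_\lambda$.

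\subsection{Jordan algebras}

Let $T$ be the free non-unital associative algebra on $V$, let $*$ be the reversal of words, and let $T^{\pm}$ be its eigenspaces. We put $J=\SJord(V)\subset T^+$. In any Jordan algebra $A$, the operators
\[
D_{f,g}h=f\circ(g\circ h)-g\circ(f\circ h)
\]
are derivations, and they span the Lie algebra $\Inner(A)$. In $T$ we have $D_{f,g}h=\frac14[[f,g],h]$. We use the following facts.
\begin{itemize}
\item[(J1)] There are no s-identities of degree at most $7$, and $G_8$ is a nonzero s-identity of degree $8$ (\cite{Gl,Gl2}, see also \cite[Sec.~2]{KM}).
\item[(J2)] There are no s-identities in three variables of degree at most one in one of them \cite{Mac}.
\item[(J3)] The map $f\wedge g\mapsto D_{f,g}$ factors through $\mathcal{B}(A)=\Lambda^2A/\k\{f\wedge f^2\}$, and the map $f\wedge g\mapsto[f,g]$ is an isomorphism $\mathcal{B}(J)\cong[J,J]$ \cite[Lemma 5 and Corollary 2]{KM}.
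\item[(J4)] If $A$ is generated by $V$, then $A=V+V\circ A+\Inner(A)V$. Indeed, the Tits--Kantor--Koecher algebra $\mathfrak g=\mathfrak{sl}_2\otimes A\oplus\Inner(A)$ is generated by $\mathfrak{sl}_2\otimes V$, so it equals $\mathfrak{sl}_2\otimes V+[\mathfrak{sl}_2\otimes V,\mathfrak g]$.
\end{itemize}

By a \emph{substitution} we always mean a substitution of Jordan elements for generators.

\begin{definition}
Let $M$ be a functor on which substitutions act. An element of $M(V)$ is \emph{composite} if it is a linear combination of elements $m(f)$, where $m(z)\in M(V\oplus\k z)$ is linear in $z$, and $f\in J$ has degree at least two. The space of composite elements is denoted $M^c$.
\end{definition}

Every Jordan monomial of degree at least two contains a product of two generators. Hence it is enough to take $f=u\circ v$ with $u,v\in V$ in this definition. For the same reason, $\Jord(n)$ does not contain the sign representation for $n\ge2$.

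\subsection{Kantor doubles}\label{sec:Kantor}

Let $P=S(\Lie(V\oplus B))$ be the free Poisson superalgebra on generators $a(x)\in V$ and $b(x)\in B$, where $x\in V$. A \emph{monomial} is a product of Lie monomials, and its factors of length one are called \emph{linear}. Its \emph{weight} is the number of letters from $B$ minus twice the number of brackets.

Let $U$ be the free associative superalgebra on the same generators, with half of the supercommutator as its Lie bracket. The Poincar\'e--Birkhoff--Witt symmetrization identifies $U$ with $P$ as a vector space. The weight defines an increasing algebra filtration of $U$, whose associated graded Poisson algebra is $P$. We adjoin to $U$ an odd element $\xi$ that supercommutes with $U$ and satisfies $\xi^2=-1$, and consider the embedding
\[
\iota\colon T\to U\oplus\xi U,\qquad \iota(x)=a(x)+\xi b(x).
\]
The elements $\alpha+\xi\beta$ with $\alpha$ of weight at most $0$ and $\beta$ of weight at most $1$ are closed under the Jordan product. Thus $\iota(f)$ has this form for $f\in J$, and we define $a(f),b(f)\in P$ as the components of $\alpha$ and $\beta$ of weights $0$ and $1$. For even $f,g\in J$, we get the formulas of the Kantor double \cite{Ka,Sh}:
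\begin{equation}\label{eq:Kantor}
\begin{aligned}
a(f\circ g)&=a(f)a(g)+\{b(f),b(g)\},\\
b(f\circ g)&=a(f)b(g)+a(g)b(f).
\end{aligned}
\end{equation}
They imply that
\begin{equation}\label{eq:brel}
b(f^2)b(f)=0,\qquad b(D_{f,g}h)=\{b(f)b(g),b(h)\}.
\end{equation}
A substitution $z\mapsto f$ acts on $P$ by $a(z)\mapsto a(f)$, $b(z)\mapsto b(f)$.

\subsection{Regular vector bundles}

Suppose that $B$ is purely even, and put $S=S(B)$. A vector bundle $\cE$ on $\Proj S$ is \emph{regular} if $H^i(\cE(-i))=0$ for all $i>0$. Regular bundles are globally generated, and tensor products of regular bundles are regular. For a regular bundle, the $S$-module $\Gamma(\cE)=\bigoplus_{k\ge0}H^0(\cE(k))$ is generated in degree zero and has a linear free resolution; see \cite[Sec.~1.8]{La} and \cite[Chapter 4]{Ei}. Let $\cN$ be the kernel of $B\otimes\cO\to\cO(1)$. By Bott's formula, the bundles $(\Lambda^i\cN)(1)=\Omega^i(i+1)$ are regular.

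\begin{proposition}\label{prop:tensor}
For regular bundles $\cE_1,\ldots,\cE_r$, the map
\[
\Gamma(\cE_1)\otimes_S\cdots\otimes_S\Gamma(\cE_r)\to\Gamma(\cE_1\otimes\cdots\otimes\cE_r)
\]
is surjective, and it is bijective in positive degrees.
\end{proposition}

\begin{proof}
Let $r=2$, and let $\cZ$ be the kernel of $H^0(\cE_1)\otimes\cO\to\cE_1$. Then $\cZ(1)$ is regular, so for $k\ge0$ the sequence
\[
0\to H^0(\cZ\otimes\cE_2(k))\to H^0(\cE_1)\otimes H^0(\cE_2(k))\to H^0(\cE_1\otimes\cE_2(k))\to0
\]
is exact. This proves surjectivity. Applying surjectivity to $\cZ(1)$, we see that for $k\ge1$ the left term is spanned by $H^0(\cZ(1))\otimes H^0(\cE_2(k-1))$, which vanishes in the tensor product over $S$. The general case follows by induction, since a module concentrated in degree zero remains so after tensoring with $\Gamma(\cE_i)$.
\end{proof}

We need two further facts. First, a trilinear expression that is symmetric in its first two arguments and antisymmetric in its last two is zero. Consequently, the map
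\begin{equation}\label{eq:polar}
S^{e-1}B\otimes S^2B\to S^eB\otimes B,\qquad s\otimes x^2\mapsto sx\otimes x,
\end{equation}
is surjective for $e\ge2$. Second, by a theorem of Olver \cite[Proposition 1.3.3]{SS}, the $S$-submodule of $S\otimes S_\lambda B$ generated by a summand $S_\mu B$ contains every summand $S_\nu B$ with $\nu\supset\mu$.

\section{Free Poisson algebras}\label{sec:Poisson}

This section is devoted to the subalgebra of $P$ in which the leading terms of $\iota(T)$ will lie. Unless stated otherwise, $V$ is purely odd here, so that $B$ is purely even. Lower indices of the Poisson algebras $K$ and $\Phi$ defined below, and of their ideals, refer to the weight.

\subsection{The algebra of symbols}

Let $\varphi$ be a new odd generator. Let $\delta$ be the derivation of both operations, from $P$ to the free Poisson superalgebra on $V\oplus B\oplus\k\varphi$, given by
\[
\delta a(x)=\varphi\, b(x),\qquad\delta b(x)=0.
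\]
We call $K=\ker\delta$ the \emph{algebra of symbols}. It is a Poisson subalgebra of $P$, graded by the degree, by the weight, and by the number of brackets. By \eqref{eq:Kantor} and induction, $\delta a(f)=\varphi\,b(f)$ and $\delta b(f)=0$ for all $f\in J$. Hence $b(J)\subset K_1$, and $K$ is stable under substitutions.

The bracket-free part of $P$ is the de Rham algebra of $S(V)$, with $b(x)=d\,a(x)$, and there $\delta=\varphi\,d$. We put $W_n=d\,S^nV\subset K_1$ and $W=\bigoplus_{n\ge1}W_n$; thus $W_1=B$. The module $M_i=\Gamma((\Lambda^i\cN)(1))$ consists of the closed forms of positive weight with coefficients of degree $i$, and it is generated by $W_{i+1}$.

Let $Y_{p,k}$ be the $S_p$-module spanned by the multilinear monomials in $p$ letters that have $k$ brackets and no linear factors. It vanishes unless $2k\ge p$. We consider the following direct sum of regular bundles, in which the factors $\cN(1)$ are permuted as odd objects:
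\[
\cE=\bigoplus_{i,j,p,k}(\Lambda^i\cN)(1)\otimes\Bigl(\bigl(\cN(1)^{\otimes j}\otimes B^{\otimes(p-j)}\bigr)\otimes_{S_j\times S_{p-j}}Y_{p,k}\Bigr)\otimes\cO(2k-p).
\]

\begin{proposition}\label{prop:grK}
Equip $K$ with the increasing filtration by the number of linear factors from $B$. Then the $S$-module $\gr K_{\ge1}$ equals $\Gamma(\cE)$, with $\gr K_w=H^0(\cE(w-1))$. For $w\ge1$, the space $K_w$ is spanned by Poisson monomials in elements of $W$.
\end{proposition}

\begin{proof}
We write $P=S\otimes\mathbf F(V,B)$, where $\mathbf F(V,B)=S(V)\otimes S(\Lie_{\ge2}(V\oplus B))$. Consider a monomial of weight $w$ with $k$ brackets and $p$ letters inside brackets, $j$ of which are from $V$. It has $e=w+j+2k-p$ linear factors from $B$.

The derivation $\delta$ raises $e$ by at most one. The part $\delta_0$ that raises $e$ replaces one letter $a(x)$ by $\varphi$ and multiplies the result by $b(x)$. This map is $S$-linear. At the point of $\Proj S$ given by a linear form $\ell$, it is the polarization operator $a(x)\mapsto\ell(x)\varphi$, whose kernel is $\mathbf F(\ker\ell,B)$. Therefore the weight $w$ part of $\ker\delta_0$ is $H^0(\cE(w-1))$, and this space contains $\gr K_w$.

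Conversely, by Proposition \ref{prop:tensor}, a summand of $H^0(\cE(w-1))$ is spanned by products of an element of $W_{i+1}$, of $j$ elements of $W_2=H^0(\cN(1))$, of $p-j$ elements of $B$, of an element of $Y_{p,k}$, and of an element of $S$. Insert the $p$ elements of $W_2$ and $B$ into the element of $Y_{p,k}$, and multiply by the other two. The result is a Poisson monomial in elements of $W$ whose leading term is the given product.
\end{proof}

\begin{example}\label{ex:dim}
The multilinear part of $H^0((\Lambda^i\cN)(e))$ has dimension $\binom{i+e-1}{i}$. In degree $4$, the multilinear parts of $K_2$ and $K_3$ therefore have dimensions $3+6=9$ and $3$. In degree $5$, they have dimensions $4+10\cdot2+5\cdot3=39$ and $6+10=16$. The successive terms count the summands with no bracket, with one factor $\{b,b\}$, and with one factor $\{a,b\}$.
\end{example}

Multiplication by $B$ defines two maps
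\begin{align*}
\kappa_w&\colon\Lambda^2B\otimes K_w\to B\otimes K_{w+1},& x\wedge y\otimes m&\mapsto x\otimes ym-y\otimes xm,\\
\pi_w&\colon S^2B\otimes K_w\to B\otimes K_{w+1},& xy\otimes m&\mapsto x\otimes ym+y\otimes xm.
\end{align*}
Let $Z\subset\Lambda^2B\otimes B$ and $Z'\subset S^2B\otimes S^2B$ be the kernels of the restrictions of $\kappa_1$ and $\pi_2$.

\begin{corollary}\label{cor:Koszul}\leavevmode
\begin{itemize}
\item[(a)] We have $\ker\kappa_w=ZK_{w-1}$ for $w\ge2$, and $\ker\pi_w=Z'K_{w-2}$ for $w\ge3$.
\item[(b)] For $w\ge3$, the map $\pi_w$ is surjective, and the image of $\kappa_{w-1}$ is the kernel of the multiplication $B\otimes K_w\to K_{w+1}$.
\item[(c)] Statement \textup{(b)} remains true, with the same $B$, if $K$ is replaced by the part $K'$ of $K(V\oplus\k z)$ that is linear in $z$.
\end{itemize}
\end{corollary}

\begin{proof}
It is enough to prove (a) for $\gr K$. There the two kernels are $H^0(\Lambda^2\cN\otimes\cE(w-1))$ and $H^0(S^2\cN\otimes\cE(w-1))$. The spaces $Z$ and $Z'$ consist of the sections of the regular bundles $(\Lambda^2\cN)(1)$ and $(S^2\cN)(2)$, so Proposition \ref{prop:tensor} applies.

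Since $\gr K_{\ge1}$ has a linear resolution, the Koszul homology $H_i(B,K_{\ge1})$ is concentrated in weight $i+1$. Now take the Koszul complex for $V\oplus\k z$. Its part linear in $z$ has the subcomplex $\Lambda(B)\otimes K'_{\ge1}$, with quotient $b(z)\wedge\Lambda(B)\otimes K_{\ge1}$. By the long exact sequence, $H_i(B,K'_{\ge1})$ is concentrated in weights $i+1$ and $i+2$. For both $K$ and $K'$, the case $i=1$ gives the claim about $\kappa_{w-1}$. The case $i=0$ shows that the part of weight $w+1$ is $S^2B$ times the part of weight $w-1$, so $\pi_w$ is surjective by \eqref{eq:polar}.
\end{proof}

\subsection{Relations between symbols of Jordan elements}

Let $\Phi$ be the free Poisson superalgebra on $\Pi J$. We denote its generators by $\gen f$, give them weight one, and give the bracket weight $-2$. Let $R$ be the kernel of the homomorphism
\[
\varepsilon\colon\Phi\to K,\qquad\gen f\mapsto b(f).
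\]
For $x\in V$, we write simply $x$ for $\gen x$. We have $\Phi=\Phi^0\oplus\Phi^c$, where $\Phi^0$ is the free Poisson algebra on $B$, and $\Phi^c$ is spanned by the monomials with an entry of degree at least two. The space $R^c$ is a Poisson ideal contained in $R\cap\Phi^c$, and it contains $\Phi^cR$. Our aim is to compare $R^c$ with $R\cap\Phi^c$ in weight three.

By \eqref{eq:brel}, the ideal $R$ contains the linearization $r_1(f,g,h)$ of $\gen{f^2}\gen f$, and also
\[
r_2(f,g,h)=\{\gen f\gen g,\gen h\}-\gen{D_{f,g}h}.
\]
For odd arguments, we normalize the sign of $D$ so that this formula is unchanged. Thus, modulo $R$, the operator $\{\gen f\gen g,-\}$ is the derivation of $\Phi$ induced by $D_{f,g}$.

\begin{proposition}\label{prop:gen}\leavevmode
\begin{itemize}
\item[(a)] The map $\Phi_w\to K_w$ is surjective for $w\ge1$.
\item[(b)] For $w\ge2$, the space $K_w$ is spanned by the products $b(f_1)\cdots b(f_w)$ with $f_i\in J$.
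\item[(c)] An element of $\Phi$ of weight $w\ge2$ and degree greater than $w$, or of weight $1$ and degree greater than $3$, belongs to $\Phi^c+R$.
\end{itemize}
\end{proposition}

\begin{proof}
The bracket-free part of $b(f)$ is $d\bar f$, where $\bar f$ is the image of $f$ in $S(V)$. So (a) follows from Proposition \ref{prop:grK}, by descending induction on the number of brackets in each degree.

The expression $\gen f\gen g\{\gen h,m\}$ is symmetric in $f,g$. Its symmetrization in $g,h$ is $\gen f\{\gen g\gen h,m\}$, which is congruent to $\gen fD_{g,h}m$ modulo $R$. By \eqref{eq:polar}, a monomial with at least two linear factors and at least one nonlinear factor is therefore congruent modulo $R$ to a combination of monomials with fewer entries. A monomial of weight $w$ has at least $w$ linear factors. This proves (b), as well as (c) for $w\ge2$.

In weight one, it remains to treat the monomials $x_0\{x_1,x_2\}\cdots\{x_{2k-1},x_{2k}\}$ with $k\ge2$. Because of $r_2$, such a monomial is alternating in the $x_i\in B$ modulo $\Phi^c+R$. It is thus enough to consider $x\{x,x\}^k$ for a single \emph{even} generator $x$ of $V$. Put $a=a(x)$, $b=b(x)$, $q=\{b,b\}$. Then $b^2=0$, $b(x^2)=2ab$, and $b(x^3)=(3a^2+q)b$. Hence
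\[
bq^2=b\,\{b,b(x^3)\}-\tfrac34\,b\,\{b(x^2),b(x^2)\},
\]
and the right-hand side belongs to $\varepsilon(\Phi^c)$.
\end{proof}

We embed $W$ into $\Pi J$ by $d(x^n)\mapsto\gen{x^n}$, for even $x$. For generators $f,g,h,k$, the element $b(k\circ D_{f,g}h)$ has no bracket-free part. By the proof of (a), it equals $\varepsilon(\theta)$, where $\theta(f,g,h,k)$ is a Poisson polynomial in elements of $W$ all of whose monomials contain brackets. We obtain a relation of weight one,
\[
r_3(f,g,h,k)=\gen{k\circ D_{f,g}h}-\theta(f,g,h,k).
\]

\begin{proposition}\label{prop:pres}
Let $I$ be the Poisson ideal of $\Phi$ generated by $r_1,r_2,r_3$ with arbitrary arguments from $J$. Then $I_3=R_3$.
\end{proposition}

\begin{proof}
By Proposition \ref{prop:gen}(a), it suffices to bound the dimension of $(\Phi/I)_3$, in each degree, by that of $\gr K_3$.

The kernel of $J\to S(V)$ is the associator ideal. It is spanned by the elements $D_{f,g}h$ and $k\circ D_{f,g}h$, since $(k'\circ k)\circ m-k'\circ(k\circ m)=D_{m,k'}k$. Using $r_2$, $r_3$ and induction on the degree, we see that each $\gen f$ is congruent modulo $I$ to $d\bar f\in W$ plus monomials in $W$ that contain brackets. In particular, $W$ generates $\Phi/I$.

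Next, every relation $\sum\omega\omega'=0$ between elements of $W$ in the de Rham algebra holds in $\Phi/I$ modulo monomials with brackets. Indeed, modulo such monomials, $r_1$ gives $d(fg)\,dh=df\,d(gh)+dg\,d(fh)$ for even $f,g,h\in S(V)$. In the multilinear part of degree $n$, this reduces every product to the $n-1$ products $dx_i\,d(\prod_{j\ne i}x_j)$ with $i\ne n$, and those are linearly independent forms.

We compare monomials in $W$ of the same degree and of weight three as follows. A monomial is \emph{lower} if it has more brackets. For equal numbers of brackets, it is lower if it has fewer linear factors. If these numbers also agree, it is lower if the total degree of its bracketed entries is smaller. Let us insert a relation $\sum\omega\omega'$ as above into a nonlinear Lie monomial $u(z)$. The Leibniz rule shows that
\begin{equation}\label{eq:move}
\sum\bigl(\omega\,u(\omega')\pm\omega'\,u(\omega)\bigr)\equiv0
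\end{equation}
modulo $I$ and monomials with more brackets or fewer linear factors.

Consider now monomials with $k$ brackets, $p$ bracketed entries, and hence $l=3+2k-p\ge3$ linear factors. Since $M_i$ is generated by $W_{i+1}$, we may assume modulo lower monomials that all linear factors but one belong to $B$. For $n\ge3$, the bundle $\Lambda^{n-1}\cN$ is a summand of $\cN\otimes\Lambda^{n-2}\cN$, so Proposition \ref{prop:tensor} gives $BW_n=W_2W_{n-1}$ in the de Rham algebra. By \eqref{eq:move}, a monomial with a bracketed entry from $W_n$ is then a combination of lower ones.

So we may assume that $j$ bracketed entries are from $W_2$, that the other $p-j$ are from $B$, and that the linear factors come from $S^{l-1}B\otimes W_{i+1}$. Modulo lower monomials, the linear syzygies of $M_i$ hold for the factor from $W_{i+1}$. By \eqref{eq:move}, the linear syzygies of $M_1$ hold for each bracketed entry from $W_2$. Our monomials therefore span a quotient of
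\[
\Bigl(\bigl(M_i\otimes_SM_1^{\otimes_Sj}\bigr)_{l-1}\otimes B^{\otimes(p-j)}\Bigr)\otimes_{S_j\times S_{p-j}}Y_{p,k}.
\]
Since $l-1>0$, Proposition \ref{prop:tensor} identifies this space with the summand of $\gr K_3=H^0(\cE(2))$ that has the same indices $i,j,p,k$.
\end{proof}

\begin{theorem}\label{th:cubic}
Let $C$ be the kernel of the map $S^3(\Pi J)\to K_3$. Every element of $C$ of degree at least $7$ belongs to $C^c$.
\end{theorem}

\begin{proof}
By Proposition \ref{prop:gen}(b) and complete reducibility, there is a natural map $\Phi^0_3\to S^3(\Pi J)$ commuting with $\varepsilon$. It extends by substitutions to a projection $\Phi_3\to S^3(\Pi J)$, which sends $R_3^c$ to $C^c$. It is therefore enough to prove that $R_3\cap\Phi^c=R^c_3$ in each degree $n\ge7$.

By Proposition \ref{prop:pres}, the space $R_3/R^c_3$ is spanned by the elements $u(r_i)$, where $u(z)$ is a Poisson monomial in $B$ and $z$ that is linear in $z$, and the arguments of $r_i$ are generators.

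\smallskip
\emph{Step 1: the relations $r_1$ and $r_3$.} Both lie in $\Phi^c$; for $r_3$, note that weight and degree have the same parity on $\Phi^0$. Let $m\in R\cap\Phi^c$ and $x,y\in V$. For any $m_0(z)$, we have $\{xy,m_0(z)\}-D_{x,y}m_0(z)\in R$. Since $m\in\Phi^c$, it follows that $\{xy,m\}-D_{x,y}m\in R^c$. Since $m\in R$, we also have $D_{x,y}m\in R^c$. Hence $x\{y,m\}+y\{x,m\}\in R^c$, and \eqref{eq:polar} shows that
\begin{equation}\label{eq:bbp}
S^2B\cdot\{B,\,R\cap\Phi^c\}\subset R^c.
\end{equation}
We may assume that $u(z)=\psi\cdot\{x_1,\ldots\{x_j,z\}\ldots\}$, where $\psi$ is a monomial in $\Phi^0$. Its weight is $j+1$ for $r_1$, and $j+2$ for $r_3$. If $j>0$, then $\psi$ has at least two linear factors, and \eqref{eq:bbp} applies. If $j=0$, then $\psi$ has weight $1$ and degree $n-3>3$, or weight $2$ and degree $n-4>2$. By Proposition \ref{prop:gen}(c), we have $\psi\in\Phi^c+R$, and so $\psi r_i\in\Phi^cR\subset R^c$.

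\smallskip
\emph{Step 2: leading terms for $r_2$.} We now know that the degree $n$ part $G$ of $R_3/R_3^c$ is spanned by the elements $u(r_2)$. We must show that the map $G\to\Phi^0$ induced by the projection along $\Phi^c$ is injective.

Let $\mathsf A\subset J$ be the space of associators of degree three. The map $\alpha\mapsto b(\alpha)$ identifies it with the summand $S_{2,1}B$ of $B\otimes\Lambda^2B\subset\Phi^0$, which is spanned by the elements $v\{v,y\}$. We write $r_2(\alpha)=b(\alpha)-\gen\alpha$.

Call the number of factors of a monomial that do not belong to $B$ its \emph{level}; in particular, a linear factor $z$ is counted. Let $G^m$ be spanned by the elements $u(r_2(\alpha))$ with $u$ of level at least $m$. Let $L$ be the span of the monomials in $B$ with $m$ factors, none of which belongs to $B$. Let $L'$ be the analogous span of monomials in $B$ and $z$ that are linear in $z$. The image of $G^m$ in $\Phi^0$ has level at least $m$. Its component of level $m$ is computed by the composite
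\[
S^{e-1}B\otimes\mathsf A\otimes L'\xrightarrow{\ \lambda_1\ }S^eB\otimes\Lambda^2B\otimes L'\xrightarrow{\ \lambda_2\ }S^eB\otimes L,
\]
taken in degree $n$. Here $\lambda_1$ multiplies by the linear factor of $b(\alpha)$, and $\lambda_2$ inserts the bracket for $z$. The number $e$ is determined by $n$ and $m$, and $e\ge3$. The space on the left maps onto $G^m/G^{m+1}$. It suffices to show that the kernel of $\lambda_2\lambda_1$ maps to zero there.

The map $S^{e-1}B\otimes\mathsf A\to S^eB\otimes\Lambda^2B$ is surjective for all $e\ge2$ by \eqref{eq:polar}. By Pieri's rule, its kernel for $e\ge3$ is $S_{e,2}B\oplus S_{e-1,2,1}B$. By Olver's theorem, this kernel is generated over $S$ by $S_{2,2}B\subset B\otimes\mathsf A$. For $\sum x\otimes\alpha_x\in S_{2,2}B$, the element
\[
r=\sum x\,r_2(\alpha_x)=-\sum x\gen{\alpha_x}
\]
has degree four and lies in $R\cap S^2(\Pi J)$. By (J3), the quotient of $S^2(\Pi J)$ by the relations $r_1$ is $[J,J]$. In degree four, the multilinear part of $T^-\cap[T,T]$ has dimension $12-3=9$. By Example \ref{ex:dim}, the surjection from that quotient to $K_2$ is thus bijective in degree four. So $r$ is a combination of relations $r_1$ of degree four, and $r\in R^c$. For $s\in S^{e-2}B$ and $u\in L'$, the Leibniz rule gives
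\[
0=s\,u(r)\equiv\sum sx\,u(r_2(\alpha_x))\pmod{G^{m+1}}.
\]
Hence $G^m/G^{m+1}$ is a quotient of $S^eB\otimes\Lambda^2B\otimes L'$.

\smallskip
\emph{Step 3: the kernel of $\lambda_2$.} The kernel of $\Lambda^2B\otimes L'\to L$ is spanned by the elements
\begin{gather}
x\wedge y\otimes u(z,\{x',y'\})-x'\wedge y'\otimes u(\{x,y\},z),\label{eq:comm}\\
v\wedge y\otimes u(\{x,z\})+y\wedge x\otimes u(\{v,z\})+x\wedge v\otimes u(\{y,z\}),\label{eq:Jac}
\end{gather}
where $u$ has $m$ factors, none of which belongs to $B$. To see this, define an inverse map by marking a bracket of two generators in a monomial of $L$. Modulo \eqref{eq:comm}, the choice does not matter. This map respects each instance of the Jacobi identity: if one of its three arguments is not a generator, we mark a bracket inside that argument, and otherwise we obtain \eqref{eq:Jac}.

For $s\in S^{e-2}B$ and $\alpha,\alpha'\in\mathsf A$, we have
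\[
s\,u(r_2(\alpha),b(\alpha'))-s\,u(b(\alpha),r_2(\alpha'))=s\,u(r_2(\alpha),\gen{\alpha'})-s\,u(\gen\alpha,r_2(\alpha'))\in R^c.
\]
Modulo $G^{m+1}$, the left-hand side is \eqref{eq:comm} evaluated on the image of $s\otimes\alpha\otimes\alpha'$ in $S^eB\otimes\Lambda^2B\otimes\Lambda^2B$. Since $e\ge3$, two applications of \eqref{eq:polar} show that these images span that space. So all multiples of \eqref{eq:comm} by $S^eB$ vanish in $G^m/G^{m+1}$.

Finally, since both $\{x^2,-\}$ and $D_{x,x}$ are derivations, we have
\begin{multline*}
\{x^2,r_2(v,v,y)\}-2\{v\,r_2(x,x,v),y\}-\{v^2,r_2(x,x,y)\}\\
=-r_2(x,x,D_{v,v}y)+2r_2(v,D_{x,x}v,y)+r_2(v,v,D_{x,x}y)\in R^c.
\end{multline*}
Insert the left-hand side into $u\in L'$, and multiply by $s\in S^{e-2}B$. Modulo $G^{m+1}$, the result is \eqref{eq:Jac} multiplied by $4sxv$. Applying \eqref{eq:polar} first to $v$ and then to $x$, we see that the elements $sxv\otimes x\wedge v\wedge y$ span $S^eB\otimes\Lambda^3B$. So all multiples of \eqref{eq:Jac} by $S^eB$ vanish as well.
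\end{proof}

\section{Free associative algebras}\label{sec:ass}

We now transfer these results to $T$, and find the skew elements whose adjoint action preserves Jordan elements. From here on, $V$ is purely even.

Let $F_w\subset T$ consist of the elements $f$ for which $\iota(f)$ has weight at most $w$, and put $F_w^{\pm}=F_w\cap T^{\pm}$. For $f\in F_w$, we write the weight $w$ component of $\iota(f)$ as $\xi^w\sigma_w(f)$, and call $\sigma_w(f)\in P$ the \emph{symbol} of $f$. The filtration and the symbols are compatible with substitutions. We have $J\subset F_1$ and $\sigma_1=b$ on $J$. Also, $F_iF_j\subset F_{i+j}$, with
\[
\sigma_{i+j}(fg)=(-1)^{ij}\sigma_i(f)\sigma_j(g)=\sigma_j(g)\sigma_i(f).
\]

\begin{proposition}\label{prop:symbol}
The weight $w$ components of $\iota(f^*)$ and $\iota(f)$ differ by the factor $(-1)^{w(w-1)/2}$. For $w\ge2$, the symbol is an isomorphism $F_w/F_{w-1}\cong K_w$.
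\end{proposition}

\begin{proof}
The super anti-automorphism of $U$ that fixes the generators acts by $(-1)^k$ on monomials of $P$ with $k$ brackets. On words with $m$ odd letters, it differs from reversal by $(-1)^{m(m-1)/2}$. The sign produced by moving all factors $\xi$ to the left depends only on $m$. Since $w=m-2k$, the first statement follows.

Adjoin to $U$ an odd generator $\varphi$ of weight $-1$, and consider the derivation
\[
\Delta a(x)=\varphi b(x)-b(x)\varphi,\qquad\Delta b(x)=\varphi a(x)-a(x)\varphi,\qquad\Delta\xi=0.
\]
It preserves the weight filtration and induces $2\delta$. We have $\Delta\iota(f)=[\xi\varphi,\iota(f)]$ for generators, and hence for all $f\in T$. If $f\in F_w$, the right-hand side has weight at most $w-1$, so $\sigma_w(f)\in K_w$. Surjectivity follows from Proposition \ref{prop:gen}(b).
\end{proof}

Thus the filtration of $T^+$ jumps only at $w\equiv0,1\pmod4$, and that of $T^-$ only at $w\equiv2,3\pmod4$. In particular,
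\[
F_2^+=F_1^+,\qquad F_1^-=F_{-1}^-,\qquad[J,J]\subset F_2^-,\qquad[F_2^-,J]\subset F_1^+,\qquad J\circ F_{-1}^-\subset F_{-1}^-.
\]

\begin{proposition}\label{prop:cyclic}
Let $g\in F_2^-$ be multilinear, and let $z$ be one of its variables. There is a unique multilinear decomposition
\[
g=\sum_{y\ne z}[y,h_y]+z\circ g',
\]
and it satisfies $h_y\in F_1^+$ and $g'\in F_{-1}^-$. If $g\in[T,T]$, then $g'=0$.
\end{proposition}

\begin{proof}
Modulo commutators with the letters $y\ne z$, every word can be rotated so as to begin with $z$. This gives existence. In degree $n$, uniqueness follows from $n\cdot(n-1)!=n!$, and the last claim is seen by passing to cyclic words. By uniqueness, $h_y\in T^+$ and $g'\in T^-$. In the same way, the Leibniz rule shows that a multilinear Poisson polynomial in letters $c_1,\ldots,c_n$ is uniquely of the form $\sum_{i<n}\{c_i,p_i\}+c_np_n$.

Suppose that all $h_y\in F_{4k+1}$ and $g'\in F_{4k-1}$, where $k\ge1$. By Proposition \ref{prop:symbol}, we can write $\iota(h_y)\equiv\xi\beta_y+\alpha_y$ modulo weights at most $4k-3$, and $\iota(g')\equiv\xi\beta+\alpha$ modulo weights at most $4k-5$. Here $\beta_y,\alpha_y,\beta,\alpha$ have weights $4k+1$, $4k$, $4k-1$, $4k-2$. The component of $\iota(g)$ of weight $4k-1\ge3$ vanishes, which means that
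\[
2\sum_{y\ne z}\bigl(\{a(y),\beta_y\}+\{b(y),\alpha_y\}\bigr)+a(z)\beta+b(z)\alpha=0.
\]
We apply uniqueness in $P$ for each choice of one of the letters $a(x),b(x)$ for every variable $x$, and find that $\alpha_y,\beta_y,\alpha,\beta$ all vanish. So $k$ can be decreased by one, until it reaches zero.
\end{proof}

We come to the complex mentioned in the introduction. The generators $\mathfrak{sl}_2\otimes V$ act on the Lie algebra $\mathfrak{sl}_2\otimes T^+\oplus T^-$ of $2\times2$ matrices over $T$. Up to normalization, the adjoint component of this action is the map
\[
\partial\colon V\otimes T\to T^+,\qquad\partial(x\otimes t)=\tfrac12(xt+t^*x).
\]
It equals $x\circ t$ for $t\in T^+$, and $\frac12[x,t]$ for $t\in T^-$. We define
\[
\rho\colon X=\Lambda^2V\otimes T^+\oplus S^2V\otimes T^-\to V\otimes T,\qquad\rho(x\otimes y\otimes t)=x\otimes ty-y\otimes t^*x.
\]
In degrees at least three, $\ker\partial=\rho(X)$. Indeed, once $V\otimes T$ is viewed inside $T$, both sides are the span of the elements $xty-yt^*x$.

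We filter $X$ by its last tensor factor. Then $\rho(F_wX)\subset V\otimes F_{w+1}$. For $w\ge2$, the induced map on symbols is, up to a nonzero scalar, $\pi_w$ if $w\equiv0,1\pmod 4$, and $\kappa_w$ if $w\equiv2,3\pmod4$.

\begin{proposition}\label{prop:reduce}
Suppose that $c\in V\otimes F_w$ and $\partial c\in F_1$. Then $c-\rho(t)\in V\otimes F_2$ for some $t\in F_{w-1}X$. The same holds if $T$ is replaced by the part of $T(V\oplus\k z)$ that is linear in $z$, the tensor factors $V$ being unchanged.
\end{proposition}

\begin{proof}
It is enough to show that, for $w\ge3$, the symbol of $c$ is the symbol of an element of $\rho(F_{w-1}X)$. For $w\equiv1,2\pmod 4$, this is the surjectivity of $\pi_{w-1}$. For $w\equiv0,3\pmod 4$, we have $\sigma_{w+1}\partial(x\otimes t)=\pm b(x)\sigma_w(t)$. So the symbol of $c$ lies in the kernel of multiplication, which is the image of $\kappa_{w-1}$. In both cases we have used Corollary \ref{cor:Koszul}(b) or (c).
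\end{proof}

We need the following description of Jordan elements as a tool; a criterion of a different kind is given in \cite{MS}.

\begin{corollary}\label{cor:Jordan}
We have $F_1^+=J$.
\end{corollary}

\begin{proof}
We use induction on the degree $n$, and work with multilinear elements; the case $n\le2$ is clear. Since $\partial$ is surjective, Proposition \ref{prop:reduce} shows that $F_1^+=V\circ F_1^++[V,F_2^-]$ in degree $n$. So $F_1^+/J$ is spanned by the classes of the elements $[y,g]$ with $g\in F_2^-$.

Let $x\ne y$ be any other variable. By Proposition \ref{prop:cyclic} and induction, $g\equiv x\circ g'$ modulo $[J,J]$, where $g'\in F_{-1}^-$. Moreover, $[y,[J,J]]\subset J$, and
\[
[y,x\circ g']+[x,y\circ g']=x\circ[y,g']+y\circ[x,g']\in J
\]
by induction. Thus every transposition $(x\,y)$ changes the sign of the class of $[y,g]$, and $F_1^+/J$ is a multiple of the sign representation. But the only alternating elements of $T$ are the multiples of the standard polynomial, whose symbol in weight $n$ is nonzero.
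\end{proof}

\begin{theorem}\label{th:skew}
The space $F_2^-$ is spanned by the elements $[f,h]$ and $[f,h]^3$ with $f,h\in J$. In degrees at least $7$, it is also spanned by $[J,J]$ and the elements $(u\circ v)\circ g$ with $u,v\in V$ and $g\in F_{-1}^-$.
\end{theorem}

\begin{proof}
Let $T_{(k)}$ be the span of the products of at most $k$ Jordan elements. Such products are alternating modulo $T_{(k-1)}$, so reversal acts on $T_{(k)}/T_{(k-1)}$ by $(-1)^{k(k-1)/2}$. Therefore
\[
T^-\cap T_{(4)}=T^-\cap T_{(3)}=[J,J]+\psi(\Lambda^3J),
\]
where $\psi$ is the alternated product. By Proposition \ref{prop:cyclic}, Corollary \ref{cor:Jordan} and induction on the degree, $F_2^-$ is contained in this space. Under the identification $\Lambda^3J=S^3(\Pi J)$, the map $\sigma_3\psi$ is a nonzero multiple of $\varepsilon$. Hence $F_2^-=[J,J]+\psi(C)$. By Theorem \ref{th:cubic}, in degrees at least $7$ we have
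\begin{equation}\label{eq:skewcomp}
F_2^-=[J,J]+(F_2^-)^c.
\end{equation}
Applying Proposition \ref{prop:cyclic} to the variable for which $u\circ v$ is substituted, we obtain the second statement.

Let us examine the multilinear parts in low degrees. In degrees $4$ and $5$, the quotient $T^-/F_{-1}^-$ has the same dimension as $K_2\oplus K_3$. By Example \ref{ex:dim}, the space $F_{-1}^-$ has dimension $12-12=0$ in degree $4$, and $60-55=5$ in degree $5$. It vanishes in lower degrees too, since Jordan multiplication by a new variable is injective. By Proposition \ref{prop:cyclic}, the quotient $F_2^-/[J,J]$ is then zero in degrees at most $5$, and has dimension $5$ in degree $6$.

The element $[x,y]^3$ belongs to $F_2^-$, because a monomial of weight at least three has at least three linear factors from $B$, while $b(x)$ and $b(y)$ are odd. It is not a sum of commutators: the matrix $\mathrm{diag}(1,1,-2)$ is a commutator whose cube has nonzero trace. It is a highest weight vector of weight $(3,3)$, so its linearizations span a five-dimensional space modulo $[J,J]$. This proves the first statement in degrees at most $6$. The general case follows from \eqref{eq:skewcomp} by induction.
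\end{proof}

\begin{remark}
For a skew element $g$ and a new variable $z$, the commutator $[g,z]$ is a Jordan element if and only if $g\in F_2^-$. Indeed, suppose that $g$ has a nonzero symbol $\sigma$ of weight $w\ge3$. Then $\iota([g,z])$ has a nonzero component proportional to $\sigma b(z)$ if $w\equiv3\pmod4$, and to $\{\sigma,b(z)\}$ if $w\equiv2\pmod4$. In both cases its weight exceeds one.
\end{remark}

\section{Free Jordan algebras}\label{sec:Jord}

It remains to lift the complex of the previous section to abstract Jordan algebras. Identity \eqref{eq:Sh} is exactly what makes this possible.

\subsection{Identities with one odd variable}

One family of representations will escape the general argument, so we treat it first.

\begin{proposition}\label{prop:odd}
There is no nonzero s-identity in an odd variable $x$ and two variables $y,z$ that is linear in $y$ and in $z$.
\end{proposition}

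\begin{proof}
We may take $y$ and $z$ even. Let $L$ be the Jordan multiplication by $x$. Since $x\circ x=0$ and $L^2=\frac12D_{x,x}$ is a derivation, the Jordan polynomials in question are spanned by the elements $L^k(L^iy\circ L^jz)$ with $k\le1$. We show that their expansions are linearly independent.

Keep only the words $x^iyx^jzx^k$, and encode them by the monomials $p^iq^jr^k$ in commuting variables. Up to nonzero scalars, our elements become the products of monomials in $p^2-q^2$ and $q^2-r^2$ with the eight polynomials
\begin{gather*}
1,\qquad p+q,\quad q+r,\quad p+r,\\
(p+q)(q+r),\quad(p-r)(p+q),\quad(p-r)(q+r),\qquad(p+q)(q+r)(p+r).
\end{gather*}
The ring $\k[p,q,r]$ is a free module over $\k[p^2-q^2,q^2-r^2]$. So it suffices to check, degree by degree, that these polynomials are independent modulo the ideal $(p^2-q^2,q^2-r^2)$. This is seen by evaluating them at $(1,1,1)$, $(1,1,-1)$ and $(-1,1,1)$.
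\end{proof}

\subsection{Proof of the main theorem}

Let $\widehat J$ be the free algebra on $V$ in the variety of Jordan algebras satisfying \eqref{eq:Sh}. We shall prove by induction on the degree that $\widehat J\to J$ is an isomorphism. By (J1), we may fix $N\ge8$ and assume that this holds in all degrees less than $N$, for every $V$. In those degrees we identify $\widehat J$ with $J$.

For $\ell=\sum[f,h]\in[J,J]$ of degree less than $N$, put $\widehat\ell=4\sum D_{f,h}$. By (J3), this is a well-defined derivation of $\widehat J$. For $g\in F_2^-$ of degree at most $N-2$, the Jordan element $[g,z]$ has degree less than $N$, so it defines an operator $z\mapsto\widehat g(z)$ on $\widehat J$. The two definitions agree when both apply. By Theorem \ref{th:skew}, the operator $\widehat g$ is a combination of inner derivations and operators $\Sh_{f,h}$. \emph{Hence $\widehat g$ is a derivation of $\widehat J$.} This is the only place where we use \eqref{eq:Sh}.

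\begin{proposition}\label{prop:lift}
There is a natural linear map $g\otimes y\mapsto\widehat g(y)\in\widehat J$, defined for $g\in F_2^-$ of degree $N-1$ and $y\in V$, which lifts $[g,y]$, agrees with the above definition on $[J,J]$, and has the following properties.
\begin{itemize}
\item[(a)] If $g=g_0(u\circ v)$, where $g_0(z)\in F_2^-$ is linear in $z$ and $u,v\in V$, then $\widehat g(y)$ is obtained from $\widehat{g_0}(y)$ by the same substitution.
\item[(b)] If $g\in F_{-1}^-$ has degree $N-2$ and $x\in V$, then $\widehat{x\circ g}(x)=x\circ\widehat g(x)$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $\Sigma$ be the degree $N-1$ part of $[J,J]\oplus S^2V\otimes F_{-1}^-$. Since $N-1\ge7$, Theorem \ref{th:skew} shows that $\Sigma$ maps onto the corresponding part of $F_2^-$, with $uv\otimes g\mapsto(u\circ v)\circ g$. For $g\in F_{-1}^-$ of degree $N-3$ and $t\in\widehat J$, let $Q_g(t)$ be the derivation obtained from $\widehat{z\circ g}$ by substituting $t$ for $z$. We define $\widehat c$ for $c\in\Sigma$ as above on $[J,J]$, and by $\widehat c=Q_g(u\circ v)$ for $c=uv\otimes g$.

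In any associative algebra, we have
\begin{equation}\label{eq:assoc}
[s\circ g,t]+[t\circ g,s]=[g,s\circ t].
\end{equation}
For generators $s,t$ and $g$ as above, this is an identity of degree $N-1$, so it holds in $\widehat J$. By substitution,
\begin{equation}\label{eq:Q}
Q_g(s)t+Q_g(t)s=\widehat g(s\circ t)\qquad\text{for all }s,t\in\widehat J.
\end{equation}

Let $c\in\Sigma$ be multilinear, let $x$ be one of its variables, and let $y$ be a new variable. Write the image of $c$ in $F_2^-$ as $\ell+x\circ g'$ according to Proposition \ref{prop:cyclic}; by Corollary \ref{cor:Jordan}, we have $\ell\in[J,J]$. Denoting by $\tau$ the transposition of $x$ and $y$, we claim that
\begin{equation}\label{eq:key}
(1+\tau)\bigl(\widehat c(y)-\widehat\ell(y)\bigr)=\widehat{g'}(x\circ y).
\end{equation}
Both sides are linear in $c$, so there are three cases to consider.

If $c\in[J,J]$, then $\ell=c$ and $g'=0$, and there is nothing to prove.

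If $c=uv\otimes g$ and $x$ is a variable of $g$, we decompose $z\circ g=\ell_0+x\circ g_0$. By \eqref{eq:assoc}, we have $(1+\tau)([z\circ g,y]-[\ell_0,y])=[g_0,x\circ y]$. This identity has degree $N-1$, so it holds in $\widehat J$, and \eqref{eq:key} is obtained by substituting $u\circ v$ for $z$.

Finally, let $c=xv\otimes g$. Write $Q=Q_g$ and $D=\widehat g$. In $T$ we have
\[
(x\circ v)\circ g=\tfrac14[[g,x],v]+x\circ(v\circ g),
\]
so $\widehat\ell=D_{Dx,v}$ and $\widehat{g'}=Q(v)$. Identity \eqref{eq:key} is therefore the linearization of
\[
Q(x\circ v)x-D_{Dx,v}x=x\circ Q(v)x.
\]
By \eqref{eq:Q}, we have $Q(x)x=x\circ Dx$. Using \eqref{eq:Q} twice more, together with the fact that $D$ and $Q(x)$ are derivations, we find
\begin{align*}
Q(x\circ v)x&=D\bigl((x\circ v)\circ x\bigr)-Q(x)(x\circ v)\\
&=(x\circ v)\circ Dx-(x\circ Dx)\circ v+x\circ\bigl(D(x\circ v)-Q(x)v\bigr)\\
&=D_{Dx,v}x+x\circ Q(v)x.
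\end{align*}
This proves \eqref{eq:key}.

If $c$ maps to zero in $F_2^-$, then \eqref{eq:key} says that $\widehat c(y)$ changes sign under every transposition $(x\,y)$. It is thus an alternating Jordan polynomial, and so it vanishes. Consequently $\widehat c(y)$ depends only on the image of $c$, and the required map is defined. Property (a) follows by applying Proposition \ref{prop:cyclic} to $g_0$ and $z$. Property (b) is \eqref{eq:key} for an element $c$ that maps to $x\circ g$.
\end{proof}

\begin{theorem}\label{th:main}
The map $\widehat J\to J$ is an isomorphism. In other words, every s-identity follows from \eqref{eq:Sh}.
\end{theorem}

\begin{proof}
We continue the induction. Let $E$ be the kernel in degree $N$. On the degree $N$ part of $V\otimes F_2=V\otimes J\oplus V\otimes F_2^-$, we define a map $\mu$ to $\widehat J$ by
\[
\mu(x\otimes f)=x\circ f\quad(f\in J),\qquad\mu(x\otimes g)=-\tfrac12\widehat g(x)\quad(g\in F_2^-).
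\]
It lifts $\partial$, and it is surjective in degree $N$ by (J4). Since $\ker\partial=\rho(X)$, we have $E=\mu\rho(X')$, where $X'$ consists of the elements $t\in X$ of degree $N$ with $\rho(t)\in V\otimes F_2$. We prove by induction on $w$ that $\mu\rho$ vanishes on $X'\cap F_wX$ for $w\le N-3$.

We begin with $F_1X=\Lambda^2V\otimes J\oplus S^2V\otimes F_{-1}^-$. For $f\in J$, we have $fy=f\circ y+\frac12[f,y]$, and so
\[
\mu(x\otimes fy)=x\circ(f\circ y)-f\circ(y\circ x)+y\circ(f\circ x).
\]
This is symmetric in $x$ and $y$, so $\mu\rho$ vanishes on the first summand. For $g\in F_{-1}^-$, Proposition \ref{prop:lift}(b) gives
\[
\mu\rho(x\otimes x\otimes g)=2\mu(x\otimes gx)=x\circ\widehat g(x)-\widehat{x\circ g}(x)=0.
\]

Now let $t\in X'\cap F_wX$, where $2\le w\le N-3$. The symbol of $t$ lies in the kernel of $\kappa_w$ or, for $w\equiv0,1\pmod4$, of $\pi_w$. By Corollary \ref{cor:Koszul}(a), it is a sum of products $\zeta m$. In the first case, $\zeta\in Z$ and $m\in K_{w-1}$ has degree $N-3\ge5$. In the second case, $w\ge4$, $\zeta\in Z'$, and $m\in K_{w-2}$ has degree $N-4$. In both cases the degree of $m$ exceeds its weight, and $m$ is composite by Proposition \ref{prop:gen}. We may thus assume that $m=m_0(u\circ v)$, where $m_0(z)\in K'$.

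By Proposition \ref{prop:symbol}, the product $\zeta m_0(z)$ is the symbol of an element $t_0(z)$ of filtration $w$, in which $z$ occurs only in the last tensor factor. The last tensor factor of $\rho(t_0)$ then lies in $F_w$. By the second part of Proposition \ref{prop:reduce}, we can change $t_0$, keeping its symbol, so that $\rho(t_0)\in V\otimes F_2$. The formulas defining $\mu$ send $\rho(t_0(z))$ to an element of $\widehat J$ of degree $N-1$. That element lifts $\partial\rho(t_0)=0$, so it is zero. By Proposition \ref{prop:lift}(a), it follows that $\mu\rho(t_0(u\circ v))=0$. Subtracting the elements $t_0(u\circ v)$ from $t$, we arrive in $X'\cap F_{w-1}X$. This completes the induction on $w$.

We conclude that $E$ is a subquotient of the degree $N$ part of $X/F_{N-3}X$, which is contained in $V\otimes V\otimes\Lambda^{N-2}V$. So every irreducible summand of $E$ has a Young diagram with a column of length at least $N-2$. Evaluating it on an odd space, taking a highest weight vector, and linearizing two of its arguments, we would get a nonzero s-identity of the kind excluded by Proposition \ref{prop:odd}. Hence $E=0$.
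\end{proof}

\begin{proof}[Proof of the main theorem]
By Theorem \ref{th:main}, the s-identities of degree $8$ form the $GL(V)$-module generated by \eqref{eq:Sh}. It is a quotient of
\[
S_{3,3}V\otimes S^2V=S_{5,3}V\oplus S_{4,3,1}V\oplus S_{3,3,2}V.
\]
The first two summands are excluded by (J2). So this module is irreducible, and it is generated by its nonzero element $G_8$. Thus $G_8$ implies \eqref{eq:Sh}, and with it every s-identity.
\end{proof}

\subsection{Further remarks}

\subsubsection{Homomorphic images of special algebras}

By the main theorem, a Jordan algebra over $\k$ is a homomorphic image of a special Jordan algebra if and only if it satisfies $G_8$. Since the theorem is a statement about operads, the same holds for Jordan superalgebras and the superized linearization of $G_8$.

\subsubsection{A numerical check}

Propositions \ref{prop:grK} and \ref{prop:symbol} and Corollary \ref{cor:Jordan} give the dimensions $1$, $5$, $30$, $175$ for the multilinear part of $T^+/J$ in degrees $4$, $5$, $6$, $7$. These agree with the numbers of missing tetrads found by Kashuba and Mathieu \cite{KM} by a different method.

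\subsubsection{Positive characteristic}

Our argument uses complete reducibility and Olver's theorem. It gives no information about s-identities in positive characteristic, or about those of quadratic Jordan rings.

\end{document}
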